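\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\hJ}{\widehat{J}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
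\newtheorem{remark}[theorem]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}
\begin{document}
\title{On automorphisms of simple Lie algebras in even characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a simple Lie algebra of finite dimension $n$ over an algebraically closed field of characteristic $2$. We prove that $\dim\Aut(L)\geq n-Cn^{0.97}$ for an absolute constant $C$. In particular, the conjecture of Premet and Strade that $\Aut(L)$ is infinite holds in all but finitely many dimensions. More precisely, either $L$ is classical, or $H^1(L,L)$ and $H^2(L,L)$ have dimension at most $Cn^{0.97}$. In place of a classification we use an analogue of the Jacobson--Morozov theorem which is valid for every semisimple Lie algebra.
\end{abstract}
\maketitle

\section{Introduction}
By the Jacobson--Morozov theorem, a nilpotent element of a complex semisimple Lie algebra has positive degree in some $\Z$-grading, and so is contracted to zero by a one-parameter group of automorphisms. For a simple algebraic group $G$ in characteristic $2$, Stewart and Thomas \cite{ST24} determine which nilpotent elements of $\Lie(G)$ have a $3$-dimensional overalgebra of each of the expected kinds. Most simple Lie algebras of characteristic $2$, however, do not come from algebraic groups. They have not been classified, and it is not known whether each of them has any one-parameter group of automorphisms at all. Premet and Strade \cite[Conjecture~1]{PS06} conjecture that every finite-dimensional simple Lie algebra over an algebraically closed field of characteristic $p>0$ has an infinite automorphism group. This is known for $p>3$, and they single out $p=2,3$ as open.

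We prove the conjecture for $p=2$ in all sufficiently large dimensions, in a much stronger form. Theorem \ref{thm:main} gives an absolute constant $C$ such that
\[\tag{$\star$}\dim\Aut(L)\geq n-Cn^{0.97}\]
for \emph{every} simple Lie algebra $L$ of dimension $n$. Moreover, unless $L$ is classical, both $H^1(L,L)$ and $H^2(L,L)$ have dimension at most $Cn^{0.97}$. It follows that a large simple Lie algebra is either classical or has a proper subalgebra of codimension $o(n)$ which is stable under all automorphisms. This is a weak form, in characteristic $2$, of the division into classical and Cartan types proposed by Kostrikin and Shafarevich \cite{KS69} for large $p$.

The starting point is to replace the grading in the Jacobson--Morozov theorem by a filtration. Theorem \ref{thm:JM} says that a nilpotent element of any semisimple Lie algebra has positive degree in a filtration whose graded algebra is again semisimple. If such a filtration does not come from a grading, it gives a proper degeneration, and Block's theorem extracts a new simple algebra from this. Theorem \ref{thm:terminal} determines, apart from algebras of dimension at most $720$, where the process can stop. Theorem \ref{thm:short} shows that it can be carried out in short steps, and bounds the cohomology of each algebra by that of the next.

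We do not settle the conjecture in the finitely many dimensions where $(\star)$ is vacuous. The constant $C$ is effective but very large. Simplicity is essential: Remark \ref{rem:finite} uses the $3$-dimensional simple algebra $\s$ studied in \cite{ST24} to build arbitrarily large semisimple Lie algebras with finite automorphism groups.

For $p>5$, a proof of the conjecture without the classification comes out of Premet's work on strong degeneration \cite{Pre86}. In characteristic $2$, automorphism groups have been computed for particular algebras and families, for instance in \cite{Hog82,Eic10,GGRZ}. Simple algebras appear as filtered deformations of semisimple ones in the work of Skryabin \cite{Skr98} and of Grishkov and Zusmanovich \cite{GZ} on small toral rank. The study of the radical of the graded algebra goes back to Weisfeiler \cite{Wei78}, and our way of removing it is analogous to Langton's semistable reduction \cite{Lan75}. For other work on presentations of current algebras, see \cite{ZZ}.

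\section{Preliminaries and notation}
\subsection{Conventions}
The field $\kk$ is algebraically closed of characteristic $2$. Lie algebras are finite-dimensional unless defined by a presentation, and algebraic groups are reduced. \emph{Semisimple} means that there is no non-zero abelian ideal. Cohomology is computed with alternating cochains. Our general references are \cite{Jac62,Str04}.

For $S$ simple, $S_p$ is the restricted subalgebra of $\Der S$ generated by $S$. It is spanned by the iterated $[2]$-powers of any basis of $S$, and $S$ is its only minimal ideal. An element $x$ is \emph{square-zero} if $x^{[2]}=0$.

We use Jacobson's form of Engel's theorem: a graded Lie algebra acts nilpotently on a module if each of its homogeneous elements does. We write $\fa=\fa^0\oplus\fa^1$ for the Fitting decomposition of a Lie algebra under a given derivation, which is nilpotent on $\fa^0$ and invertible on $\fa^1$. Then $[\fa^0,\fa^1]\subseteq\fa^1$, and $\fa^1+[\fa^1,\fa^1]$ is an ideal.

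\subsection{Current algebras}\label{sec:current}
Let $\OO_m=\kk[\xi_1,\dots,\xi_m]/(\xi_1^2,\dots,\xi_m^2)$, with maximal ideal $\m$ and monomials $\xi^A=\prod_{i\in A}\xi_i$. Put $W(m)=\Der\OO_m$, and let $S(m)'$ be the derived algebra of its subalgebra of divergence-free elements.

By a \emph{current algebra} we mean $J\cong S\otimes\OO_m$, with $S$ simple and $m\geq0$. Its ideals are the $S\otimes I$ with $I$ an ideal of $\OO_m$, so the proper ones lie in the nilpotent radical $S\otimes\m$. Hence $J=J^1+[J^1,J^1]$ for any inner derivation which is not nilpotent.

By Block's theorem \cite{Blo69}, every minimal ideal of a semisimple Lie algebra is a current algebra, and $\Der J=(\Der S\otimes\OO_m)\rtimes W(m)$. The split surjection $\Aut J\to\Aut S\times\GL(\m/\m^2)$ has unipotent kernel. So, by conjugacy of maximal tori, whenever $J$ is $\R$-graded we may assume that $S$ is graded and the $\xi_i$ are homogeneous.

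Suppose a restricted subalgebra $D\subseteq W(m)$ preserves no non-zero proper ideal, and let $D_0$ be the stabiliser of $\m$ in $D$. Then $\OO_m$ embeds in $\Hom_{u(D_0)}(u(D),\kk)$, so $\dim D/D_0=m$. We say that $D$ is \emph{transitive}.

The universal central extension $\hJ$ of a perfect Lie algebra $J$ is a quotient of $\bigwedge^2J$, and maps uniquely onto every perfect central extension of $J$. Derivations and gradings lift uniquely to it, and $H^1(\hJ,\kk)=H^2(\hJ,\kk)=0$; see \cite[\S1]{vdK73}. Regarding $S$ as a module through $S\otimes\OO_m\to S$, we put
\[h(S,m)=\dim H^1(\hJ,S)+\dim H^2(\hJ,S),\qquad J=S\otimes\OO_m.\]

\begin{lemma}\label{l:inflation}
Let $\fa'\to\fa$ be a central extension and $M$ an $\fa$-module with $M^\fa=0$. Then $H^i(\fa,M)\to H^i(\fa',M)$ is injective for $i=1,2$.
\end{lemma}
\begin{proof}
This is clear for $i=1$. If $\fa'\to\fa$ lifts to an extension of $\fa$ by $M$, then the lift takes the central kernel into $M^\fa=0$, and so splits the extension.
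\end{proof}

\subsection{Filtrations}
A \emph{filtration} of $\g$ is a function $v:\g\to\R\cup\{\infty\}$, infinite exactly at $0$, such that the sets $\{x\mid v(x)\geq r\}$ are subspaces and $v([x,y])\geq v(x)+v(y)$. Its graded algebra is $\gr_v\g$. It is \emph{split} if it comes from an $\R$-grading of the Lie algebra $\g$, and \emph{maximal} if it is maximal for the pointwise order.

A basis of $\g$ with real degrees $\delta_p$ defines a filtration precisely when $\delta_r\geq\delta_p+\delta_q$ for all non-zero structure constants $c_{pq}^r$. Every filtration arises from such an \emph{adapted} basis, and the graded algebra retains the constants for which equality holds. We can replace the degrees by integers while keeping the signs of all $\delta_p-\delta_q$ and $\delta_r-\delta_p-\delta_q$. This affects neither the Lie algebra $\gr_v\g$ nor whether $v$ is split.

\subsection{Classical algebras}\label{sec:classical}
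Let $\dim V=d\geq5$, and let $\mathfrak{o}(V,b)$ be the Lie algebra of self-adjoint operators for a non-degenerate symmetric bilinear form $b$, alternating or not. Each of $\mathfrak{gl}(V)$ and $\mathfrak{o}(V,b)$ has exactly one non-abelian composition factor; in the second case its dimension lies between $\binom d2-2$ and $\binom d2$ \cite{CS}. We call these simple algebras \emph{classical}.

A simple algebra $S$ has \emph{matrix type} if the non-zero weights on $S$ of some torus in $S_p$ can be listed without repetition as $\alpha_{ij}$, where $\{i,j\}$ runs over the pairs in a set of size at least $7$, so that for distinct $i,j,k,l$,
\[\alpha_{ij}+\alpha_{jk}=\alpha_{ik},\qquad\text{and}\qquad\alpha_{ij}+\alpha_{kl}\text{ is not a weight.}\]
We show in Section \ref{sec:matrix} that such algebras are classical.

\section{Extending nilpotent elements to maximal filtrations}
The first result holds in any characteristic.

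\begin{theorem}\label{thm:JM}
Let $\g$ be semisimple and let $T\subseteq\Aut\g$ be a torus, possibly trivial.
\begin{enumerate}
\item A filtration $v$ is maximal if and only if $\gr_v\g$ is semisimple.
\item Every $T$-stable filtration lies below a $T$-stable maximal filtration.
\item If a $T$-stable subalgebra $\n$ acts nilpotently on $\g$, then some $T$-stable maximal filtration is positive on $\n$.
\item If $v$ is not split, then $\dim\Aut(\gr_v\g)>\dim\Aut\g$.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose $v\geq-c$ with $c>0$. If $a>0$ is a value of $v$ and there is no value in $[a-c,a)$, then $\{v\geq a\}$ is a nilpotent ideal, which is impossible. So $v\leq c\dim\g$ on $\g\setminus\{0\}$. By Zorn's lemma, any $T$-stable filtration lies below some $v$ which is maximal among $T$-stable filtrations.

If $\gr_v\g$ is not semisimple, the last non-zero term $A$ of the derived series of its radical is a graded $T$-stable abelian ideal. Choose an adapted basis of weight vectors, part of which lifts a basis of $A$, and raise the degrees in that part by a small $\eta>0$. The strict inequalities $\delta_r>\delta_p+\delta_q$ survive as $\eta$ is small, and the others survive as $A$ is an abelian ideal. This contradicts maximality.

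Conversely, suppose $\gr_v\g$ is semisimple and $v\leq v'$. The finitely many values of $v'-v$ are $0$ or at least some $\eta>0$. A non-zero commutator of $j$ homogeneous elements of the kernel of $\gr_v\g\to\gr_{v'}\g$ has a representative with $v'-v\geq j\eta$. So the kernel is nilpotent, hence zero, and $v=v'$. This proves (i) and (ii).

For (iii), give degree at least $j\eta$ to the $j$th term of the lower central series of $\n$, and degree at least $j\eta-1$ to $(\ad\n)^j\g$ for $j\geq0$. For small $\eta>0$ this defines a filtration, to which we apply (ii).

For (iv), take $v$ integral, and let $\lambda$ be the cocharacter of $\GL(\g)$ defined by an adapted basis. The bracket $\mu_0$ of $\gr_v\g$ is the limit under $\lambda$ of the bracket $\mu$ of $\g$. If $\mu_0$ is not in the orbit of $\mu$, its orbit has smaller dimension and we are done. Otherwise let $H$ be its stabiliser. The map from $\GL(\g)/H$ to the orbit is finite and bijective, so $\mu$ corresponds to a point of the attracting cell \cite{BB73} of the base point. Let $U$ be the unipotent group which preserves $v$ and acts trivially on $\gr_v\g$. The $U$-orbit of the base point is open in the cell, by comparing tangent spaces, and closed, as the cell is affine. So $\mu\in U\mu_0$, which says that $v$ is split.
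\end{proof}

\begin{lemma}\label{l:lift}
Let $v$ be a filtration of a Lie algebra $\fa$. Let $\fj$ be an ideal of $\fa$ and $J\subseteq\gr\fj$ a graded ideal of $\gr\fa$, both current algebras. Then $\widehat\fj$ has a filtration $v'$ such that $\widehat\fj\to\fa$ induces a perfect central extension $\gr_{v'}\widehat\fj\to J$, and
\[v'(x\cdot z)\geq v(x)+v'(z)\qquad\text{for }x\in\fa,\ z\in\widehat\fj.\]
If the data are compatible with a grading of $\fa$, so is $v'$. If the degrees of $J$ are at least $-c$, then $v\geq-2c$ on $\fj$.
\end{lemma}
\begin{proof}
Some homogeneous element of $J$ is not ad-nilpotent. It has degree $0$, so $c\geq0$. Lift it to $y\in\fj$, homogeneous if there is a grading, and take Fitting decompositions for $y$. The Fitting projections are polynomials in $\ad y$, so they respect $v$ and $\gr(\fa^1)=J^1$. We have $\fj=\fa^1+[\fa^1,\fa^1]$, which gives the last assertion.

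Identify $\widehat\fj^{\,1}$ with $\fa^1$. Let $\{v'\geq r\}$ be spanned by the $a\in\widehat\fj^{\,1}$ with $v(a)\geq r$ and the $[a,b]$ with $a,b\in\widehat\fj^{\,1}$ and $v(a)+v(b)\geq r$. The displayed inequality is clear for $x\in\fa^0$. For $x\in\fa^1$ and $z=[a,b]$ it follows on splitting the image of $z$ in $\fa$ into its Fitting components. As $v'(z)$ is at most the value of $v$ on that image, $v'$ is a filtration.

Now $\gr_{v'}\widehat\fj$ is generated by its Fitting $1$-component, which maps isomorphically to $J^1$. So it maps onto $J$. The kernel is an ideal inside the $0$-component, so it commutes with the generators and is central. The generators lie in the derived algebra, so the extension is perfect.
\end{proof}

\begin{lemma}\label{l:socle}
Let $S$ be simple, $v$ a maximal filtration of $\g=S_p$, and $\bar\g=\gr_v\g$. Then $v(x^{[2]})\geq2v(x)$ for all $x$. The algebra $\bar\g$ has a unique minimal ideal $J\cong S'\otimes\OO_m$, and is a restricted subalgebra of $\Der J$ with transitive image in $W(m)$.
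\end{lemma}
\begin{proof}
If $v(x^{[2]})<2v(x)$, then $x^{[2]}$ would have a non-zero central symbol. So the inequality holds and $\bar\g$ is restricted. Take a minimal ideal $J\subseteq\gr S$. It is graded, since there are only finitely many minimal ideals. Let $v'$ be the filtration of $\widehat S$ from Lemma \ref{l:lift}. The degree of $x\in\g$ as an operator on $(\widehat S,v')$ defines a filtration above $v$, hence equal to $v$. So $\bar\g$ acts faithfully on a perfect central extension of $J$, and therefore on $J$. Transitivity follows from Section \ref{sec:current}.
\end{proof}

If $v$ is not split in Lemma \ref{l:socle}, we write $S\rightsquigarrow(S',m)$. We call $S$ \emph{terminal} if every maximal filtration of $S_p$ is split.

The passage from $S$ to $S'$ can be repeated only finitely often. Indeed $2^m\dim S'\leq\dim S$, and $S'_p$ embeds in $\bar\g$. So either $\dim S'_p<\dim S_p$, or these dimensions agree and $\dim\Aut S'_p>\dim\Aut S_p$.

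\section{Classifying terminal algebras}
\begin{theorem}\label{thm:terminal}
If $S$ is terminal, then at least one of the following holds:
\begin{enumerate}
\item $\dim S\leq720$;
\item $S$ has matrix type;
\item $S\cong W(n)$ or $S\cong S(n)'$ for some $n\geq4$.
\end{enumerate}
\end{theorem}

For the whole of this section we assume:
\begin{center}\framebox{$S$ is terminal, $\g=S_p$, $G=(\Aut\g)^\circ$ and $T$ is a maximal torus of $G$.}\end{center}
Write $\g=\ft\oplus\bigoplus_{\alpha\in\Phi}\g_\alpha$ for the weight decomposition, with $\ft=\g_0$. We use $X,Y,Z_i$ for $\ad x,\ad y,\ad z_i$.

\subsection{Two convexity properties}
By Theorem \ref{thm:JM}, every $T$-stable filtration lies below a $T$-stable split one. The torus defining the splitting can be conjugated into $T$ inside the stabiliser of that filtration, so the latter is given by a linear form on $\R\Phi$. This has two consequences.

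\textbf{(C1)} \emph{If non-zero weight vectors generate a subalgebra which acts nilpotently, for example one meeting $\ft$ trivially, then their weights lie in an open half-space.}

\textbf{(C2)} \emph{If $0\neq z\in\g_{-\gamma}$ is square-zero, there is a linear form $\mu_z$ with $\mu_z(\gamma)\geq1$, with $\mu_z\leq1$ on $\Phi$, and with $\mu_z\leq0$ on the weights of $\ker(\ad z)$.}

The first comes from Theorem \ref{thm:JM}(iii). For the second, start with the filtration $\kk z\subseteq\ker(\ad z)\subseteq\g$ in degrees $1,0,-1$, and change the sign of the resulting form. Note that $\ad z$ is injective on $\g_\alpha$ whenever $\mu_z(\alpha)>0$. Taking $\gamma=0$ shows that $\ft$ has no non-zero nilpotent element, so it is a torus.

\begin{lemma}\label{l:line}
Suppose a line $\ell$ through $0$ contains weights on both sides of $0$. Then $\Phi\cap\ell$ is $\{\pm\gamma\}$ or $\{\pm\gamma,\pm\gamma/2\}$ for some $\gamma$. Moreover:
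\begin{enumerate}
\item if $\beta\in\Phi\cap\ell$, then $[x,y]\neq0$ for all non-zero $x\in\g_\beta$ and $y\in\g_{-\beta}$, and $\ft$ acts on $\g_\beta\oplus\g_{-\beta}$ by a single character;
\item at least one of $\g_{\pm\gamma}$ has dimension $1$;
\item if $\gamma/2\in\Phi$, all four weight spaces have dimension $1$, and $[\g_{\gamma/2},\g_{-\gamma/2}]=[\g_\gamma,\g_{-\gamma}]$ is spanned by a toral element acting as $1$ on $\g_{\pm\gamma/2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two square-zero elements $x,y$ generate the span of $x$, $y$ and $[x,y]$. If their weights lie on opposite sides of $\ell$, then (C1) forces the weights to be opposite and $[x,y]\neq0$. Every vector of non-zero weight has a last non-zero $[2]$-power. So the square-zero vectors have weights $\pm\gamma$, and all weights on $\ell$ have the form $\pm\gamma/2^i$. If $\gamma/2^i\in\Phi$, then (C1) shows that $\gamma/2^i-\gamma$ is a weight. Together with the same statement for $-\gamma$, this gives the first assertion. We also get (i) for $\beta=\pm\gamma$, the second part by applying the first to eigenvectors of $\ft$. The character of $\ft$ on $\g_{\pm\gamma}$ vanishes on $[\g_\gamma,\g_{-\gamma}]$, since $X^2=0$, and vanishes identically if $\gamma/2\in\Phi$.

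Let $\g(\ell)$ be the fixed algebra of $T'=(\ker\gamma)^\circ$, and let $N$ be its variety of square-zero elements. Examining the components of weights $\pm\gamma$ and $0$ in a square gives
\[N=\{x+y+h\mid x\in\g_\gamma,\ y\in\g_{-\gamma},\ h\in\ft,\ h^{[2]}=[x,y]\}.\]
So $N$ is homeomorphic to $\g_\gamma\times\g_{-\gamma}$. By Theorem \ref{thm:JM}(iii) for $T'$, each element of $N$ has positive degree in a split filtration, whose splitting can be chosen to commute with $T'$. Hence $N=H\g_\gamma\cup H\g_{-\gamma}$, where $H=C_G(T')^\circ$. As $N$ is irreducible, we may assume that $H\g_{-\gamma}$ is dense.

For a dense set of pairs $(x,y)$, the corresponding point of $N$ therefore lies in an abelian subspace of $N$ which projects onto $\g_{-\gamma}$. Thus for each $y'\in\g_{-\gamma}$ there is $x'\in\g_\gamma$ with $[x,y']=[x',y]$. For $y\neq0$ the map $Y$ is injective on $\g_\gamma$, so this condition is closed, and it holds for all $x$ and all $y\neq0$. Hence any two non-zero $y,y'$ define injections on $\g_\gamma$ with the same image. Some $y'+ay$ is then not injective on $\g_\gamma$, and so is zero. This proves (ii).

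Suppose $\gamma/2\in\Phi$. The squaring map $\g_{-\gamma/2}\to\g_{-\gamma}$ is a quadratic form with no non-trivial zero, so $\g_{-\gamma/2}=\kk f$. Put $F=f^{[2]}$. By (C1), $\ad F$ is injective on $\g_{\gamma/2}$ and $\ad f$ is injective on $\g_\gamma$. So these spaces are spanned by some $e$ and $E=e^{[2]}$. With $h=[e,f]$ we get $[h,e]=[E,f]\neq0$ and $0\neq[E,F]=[e,[e,F]]\in\kk h$.

The group $H$ preserves $[\g(\ell),\g(\ell)]=\langle e,h,f\rangle$. So a general element of $N$ is the square of some $ae+ch+bf$ with $ab\neq0$. The description of $N$ forces $c=0$ and $h^{[2]}=[E,F]$. Thus a multiple of $h$ is toral.
\end{proof}

Call the elements of $\Phi\cap-\Phi$ \emph{roots}. For a root $\beta$, write $\beta(t)$ for the scalar by which $t\in\ft$ acts on $\g_{\pm\beta}$, and put $\ft_\beta=[\g_\beta,\g_{-\beta}]$. Say $\beta$ is \emph{short} if $2\beta\in\Phi$ and \emph{long} otherwise, so that $\beta$ is long exactly when $\beta(\ft_\beta)=0$. Say $\beta$ is \emph{thick} if $\dim\g_\beta\geq2$. In that case $\dim\g_{-\beta}=1$, and $\pm\beta$ are the only non-zero weights on $\R\beta$.

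\subsection{Algebras with a thick root}
\begin{lemma}\label{l:thick}
Let $\epsilon_1,\dots,\epsilon_n$ be the thick roots and let $y_i$ span $\g_{-\epsilon_i}$. Then the $\epsilon_i$ are linearly independent, and the sum $M$ of all weight spaces other than the $\kk y_i$ is a restricted subalgebra.
\end{lemma}
\begin{proof}
Choose $\chi\in\ft^*$ which is non-zero on each $\ft_\beta$, and extend it by zero to $\g$. The non-zero weights of its stabiliser $\{x\mid\chi([x,\g])=0\}$ are the thick roots and the elements of $\Phi$ which are not roots. No two of these are opposite, so by (C1) some linear form $\kappa$ is positive on them. In particular, $\kappa(\alpha)>0$ whenever $\alpha\in\Phi$ and $\dim\g_\alpha\geq2$.

Suppose $[y_i,y_j]\neq0$, and let $z$ be its last non-zero $[2]$-power, of weight $-q(\epsilon_i+\epsilon_j)$. We may assume $\mu_z(\epsilon_i)>0$. Then $\ad z$ embeds $\g_{\epsilon_i}$ in a weight space on which $\kappa$ is negative, which is impossible. So the $y_i$ commute, and $\mu_{y_i}(\epsilon_j)\geq0$. If this number is positive and $j\neq i$, then $\g_{\epsilon_j}$ embeds in $\g_{\epsilon_j-\epsilon_i}$, so $\kappa(\epsilon_j)>\kappa(\epsilon_i)$. Ordering the roots by $\kappa$ makes the matrix $(\mu_{y_i}(\epsilon_j))$ unitriangular, which proves independence.

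Suppose that $y=y_i$ equals $[a,b]$, where $a,b\in M$ have weights $\alpha,\beta$, necessarily non-zero. Put $\epsilon=\epsilon_i$. By the definition of $M$, the spaces $\g_{-\alpha}$ and $\g_{-\beta}$ have dimension at most $1$. The maps
\[\ad a:\g_\epsilon\to\g_{-\beta},\qquad\ad b:\g_\epsilon\to\g_{-\alpha}\]
have no common kernel, by Lemma \ref{l:line}(i). So both are non-zero, and $\g_\epsilon$ is the sum of their kernels, which are lines.

A non-zero $x$ in the second kernel commutes with $b$ and $[x,a]$. So $\mu_x(\beta)=0$ and $\mu_x(\alpha)=1$, whence $2\alpha\notin\Phi$ and $a^{[2]}=0$. Likewise $b^{[2]}=0$, so $a$ and $b$ commute with $y$. For any $x\in\g_\epsilon$ and $t=[x,y]$ we now have
\[Y[x,a]=\alpha(t)a,\qquad Y[x,b]=\beta(t)b,\qquad\alpha(t)+\beta(t)=\epsilon(t)=0.\]
The form $x\mapsto\alpha(t)=\beta(t)$ vanishes on both kernels, so it is zero. Thus $Y$ kills $\g_{-\alpha}$ and $\g_{-\beta}$, giving the contradiction $\mu_y(\epsilon)=\mu_y(-\alpha)+\mu_y(-\beta)\leq0$. Finally, $M$ is restricted since $-\epsilon_i/2\notin\Phi$.
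\end{proof}

\begin{lemma}\label{l:witt}
Theorem \ref{thm:terminal} holds when there is a thick root.
\end{lemma}
\begin{proof}
The coinduced algebra $\Hom_{u(M)}(u(\g),\kk)$ is a copy of $\OO_n$, with generators $\xi_i$ of weights $\epsilon_i$. As $M$ is proper and restricted, it does not contain $S$. So $\g$ embeds $T$-equivariantly in $W(n)$. By independence of the $\epsilon_i$, it contains the $\partial_i$, and it is spanned by elements of the forms $\xi^A\partial_j$ with $j\notin A$, and $\xi^A\sum_{j\notin A}c_j\xi_j\partial_j$.

Write $i\to j$ if $i=j$ or $\xi_i\partial_j\in\g$; this relation is transitive. If $\xi_i$ occurs in the coefficient of $\partial_j$ in an element of $\g$, then differentiating shows that $i\to j$. So for fixed $i$, the algebra $\g$ preserves the subalgebra generated by the $\xi_l$ with $i\not\to l$. The kernel of this action is a restricted ideal containing $\partial_i$, so it is $\g$. Hence $i\to j$ for all $i,j$.

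If $n\leq3$, then $\dim S\leq24$, so let $n\geq4$. Any weight vector whose weight is not in $2\sum\Z\epsilon_i$ lies in $S$. As $\epsilon_1$ is thick, $S$ contains some $\xi_1\sum_{j>1}c_j\xi_j\partial_j$ with $c_j\neq c_l$ for some $j,l>1$. Its bracket with $\xi_j\partial_l$ gives $\xi_1\xi_j\partial_l$. Further brackets with linear vector fields give all $\xi_i\xi_j\partial_l$ with distinct indices. For distinct $i,j,l$ outside disjoint sets $A,B$ we have
\[[\xi^A\partial_j,\xi_i\xi_j\partial_l]=\xi^A\xi_i\partial_l,\qquad[\xi^A\xi_i\partial_j,\xi^B\xi_j\partial_i]=\xi^{A\cup B}(\xi_i\partial_i+\xi_j\partial_j),\]
the second formula needing no $l$. So $S$ contains all $\partial_j(f)\partial_i+\partial_i(f)\partial_j$, and these span $S(n)'$.

If the divergence takes only constant values on $S$, then it vanishes on $[S,S]=S$, and $S=S(n)'$. Otherwise, differentiating gives an element of weight $\epsilon_i$ with non-zero divergence. It follows that $S$ contains every $\xi_i\xi_j\partial_j$ with $i\neq j$, and these generate $W(n)$ together with $S(n)'$.
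\end{proof}

The same calculation shows that for $n\geq4$, both $W(n)$ and $S(n)'$ are generated by their vector fields with coefficients of degree at most $2$.

\subsection{Algebras with no thick root}
We may now assume:
\begin{center}\framebox{$\dim\g_\beta=\dim\ft_\beta=1$ for every root $\beta$.}\end{center}
Let $\gamma$ be a long root, with $\g_\gamma=\kk x$, $\g_{-\gamma}=\kk y$ and $t=[x,y]$. Let $\beta$ be a root with $\beta(t)\neq0$, with $\g_\beta=\kk b$, $\g_{-\beta}=\kk b'$ and $h=[b,b']$. Since $X^2=Y^2=0$ and $XY+YX=\ad t$, exactly one of $X,Y$ kills $b$, and exactly one kills $b'$. Replacing $\gamma$ by $-\gamma$ if necessary, suppose $Yb=0$.

If $Yb'=0$, we call the pair $(\gamma,\beta)$ \emph{exceptional}. In that case $\beta(t)h=Y[Xb,b']\in\kk t$, so $\ft_\beta=\ft_\gamma$ and $\beta$ is short. Otherwise $Xb'=0$. Then $\beta+\gamma$ is a root, and $\ft_{\beta+\gamma}$ is spanned by $h^+=\beta(t)^{-1}[Xb,Yb']$. The Jacobi identity gives
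\begin{equation}\label{eq:string}
h^+=h+\beta(t)^{-1}\gamma(h)\,t,\qquad(\beta+\gamma)(h^+)=\beta(h).
\end{equation}

\begin{lemma}\label{l:twins}
If $\beta$ and $\gamma$ are short roots with $\ft_\beta=\ft_\gamma$, then $\beta=\pm\gamma$.
\end{lemma}
\begin{proof}
Suppose not. Choose $e,f,b,b'$ of weights $\gamma,-\gamma,\beta,-\beta$ so that $t=[e,f]=[b,b']$ is toral, and put $E=e^{[2]}$ and $F=f^{[2]}$. As $t$ acts as $1$ on all four vectors, no member of either pair commutes with both members of the other. So, changing the sign of $\beta$ if necessary, $r=[e,b']$ and $r'=[f,b]$ are non-zero. Then $\rho=\gamma-\beta$ is a root. It is long, because $[r,r']\in\ft_\gamma+\ft_\beta=\kk t$ and $[t,r]=0$.

If $\gamma+\rho$ were a weight, then $\mu_{r'}(\gamma)\leq0$ and so $\mu_{r'}(-2\beta)\geq2$, which is false. Hence $[E,b']=[e,r]=0$, and symmetrically $[F,b]=0$.

Suppose $[e,b]=0$. Then $[e,r']=b$, so $E$ commutes with both $r$ and $r'$. Thus $\mu_E(\rho)=0$ and $\mu_E(-\beta)=1/2$, contrary to $[E,b']=0$. So $[e,b]\neq0$, and likewise $[f,b']\neq0$. We may therefore interchange $b$ and $b'$ to get $[E,b]=0$. Now $[E,F]$ kills $b$, a contradiction.
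\end{proof}

\begin{lemma}\label{l:noexc}
There are no exceptional pairs.
\end{lemma}
\begin{proof}
Suppose $\epsilon$ is long, with root vectors $x,y$ of weights $\pm\epsilon$, and that $Y$ kills the root vectors $e,f$ of weights $\pm\gamma$, where $\gamma$ is short and $\ft_\gamma=\ft_\epsilon$. Scale so that $t=[x,y]$ is toral, and put $E=e^{[2]}$ and $F=f^{[2]}$.

We have $\epsilon\neq\pm2\gamma$, as $[F,e]$ and $[E,f]$ are non-zero. So $\epsilon/2\notin\Phi$ by Lemma \ref{l:twins}, and $y\in S$. Since $S=S^1+[S^1,S^1]$ for $\ad t$, we can write $y=[a,b]$, with weight vectors $a,b$ on which $t$ acts as $1$. As $t=[Xa,b]+[a,Xb]$, we may assume $[Xa,b]\neq0$. Then the weight $\beta$ of $b$ is a root, and $b'=Xa$ spans $\g_{-\beta}$. Since $Xb'=0$, we have $Yb'\neq0$, so $\beta\neq\pm\gamma$. Lemma \ref{l:twins} gives $\ft_\beta\neq\kk t$, so $\beta$ forms an exceptional pair with neither $\pm\epsilon$ nor $\pm2\gamma$. Therefore $Yb=0$, and after interchanging $e$ and $f$ if necessary, $[E,b]\neq0$ and $[F,b']\neq0$.

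Since $\mu_y(\gamma)=0$, the map $Y$ is injective in weight $\epsilon-2\gamma$. But $Y[x,F]=[t,F]=0$, so $[x,F]=0$. Hence $X[F,Yb']=[F,b']\neq0$. It follows that
\[u=[e,b]=Y[e,Xb]\qquad\text{and}\qquad w=[f,Yb']=Y[f,b']\]
are non-zero. Also $\beta+\gamma+\epsilon\neq0$, since $Y$ kills $f$ but not $Xb$. So $\beta+\gamma$ and $\beta+\gamma+\epsilon$ are roots, and $Y$ is injective on the root spaces containing $Xu$ and $Xw$. Both $Y$ and $\ad t$ kill $u$ and $w$, so $YXu=YXw=0$, and thus $Xu=Xw=0$. The weights of $u$ and $w$ sum to $-\epsilon$, so $\mu_x(-\epsilon)\leq0$, a contradiction.
\end{proof}

\begin{lemma}\label{l:symmetric}
Every element of $\Phi$ is a root.
\end{lemma}
\begin{proof}
Let $c\in S$ be an eigenvector of $\ft$ whose weight $\alpha\in\Phi$ is not a root. We claim that $c$ commutes with $S\cap\ft$.

As $S$ is simple and $S\cap\ft\neq0$, there are vectors $z_i$ of weights $-\gamma_i$ such that $t=Z_1\cdots Z_kc$ is a non-zero element of $\ft$. Take $k$ minimal. Then $k\geq2$ and the order of the factors is irrelevant, so each $\gamma_i$ is a root with $\ft_{\gamma_i}=\kk t$. Omitting $Z_i$ and $Z_j$ gives a non-zero vector of weight $\gamma_i+\gamma_j$. By minimality this weight is neither zero nor a root. Hence $[z_i,z_j]=0$ and $\gamma_i\neq\pm\gamma_j$. By Lemma \ref{l:twins}, at most one $\gamma_i$ is short. If $\gamma_i$ were short, then $Z_j$ would kill both $\g_{\pm\gamma_i}$ for $j\neq i$, contrary to Lemma \ref{l:noexc}. So all $\gamma_i$ are long, and $[t,c]=\sum_i\gamma_i(t)c=0$.

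Since $S=S^1+[S^1,S^1]$ for $\ad t$, the space $S\cap\ft$ is spanned by the $\ft_\beta$ with $\beta(t)\neq0$. Fix such a $\beta$ with $\ft_\beta\neq\kk t$, and take $b,b',h$ as above. By \eqref{eq:string}, replacing $b$ by a non-zero $Z_ib$ does not change $\kk h+\kk t$. So we may assume that every $Z_i$ kills $b$.

Put $b_j=[Z_{j+1}\cdots Z_kc,b]$. Then $b_0=\beta(t)b$ and $Z_jb_j=b_{j-1}$, so $b_j\neq0$ and $Z_jb_{j-1}=0$. By induction and Lemma \ref{l:noexc}, the vectors $b_j$ and $Z_j\cdots Z_1b'$ span opposite root spaces. By \eqref{eq:string}, $\ft_{\beta+\alpha}$ is spanned by some $h'\in h+\kk t$ with $(\beta+\alpha)(h')=\beta(h)$. On the other hand, $u=Z_k\cdots Z_1b'$ satisfies $[b,u]=Z_k\cdots Z_1h=0$. So
\[[b_k,u]=[[c,b],u]=[b,[c,u]]\in\kk h.\]
Thus $h'=h$, and $h$ has the same eigenvalue on $[c,b]$ as on $b$. So $[h,c]=0$, proving the claim.

Now order the weights by a generic linear form. A simple $\Z\Phi$-graded $S$-module is determined by its highest weight and the character of $S\cap\ft$ on its highest weight vector, and it is trivial if that character is zero. So the highest weight $\alpha$ of $S$ is a root which is non-zero on $S\cap\ft$, and $\g_{-\alpha}\subseteq S$. The same applies to the lowest weight, which is therefore $-\alpha$. Hence $S\cong S^*$ as graded modules. Every element of $\Phi$ is a positive multiple of a weight of $S$, so Lemma \ref{l:line} completes the proof.
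\end{proof}

\begin{lemma}
Theorem \ref{thm:terminal} holds when there is no thick root.
\end{lemma}
\begin{proof}
By Lemma \ref{l:symmetric}, the degrees of any split filtration sum to zero. A cocharacter of $\mathrm{SL}(\g)$ under which the bracket has a limit defines a filtration whose degrees also sum to zero. It lies below a split filtration, so it is equal to it. By the Hilbert--Mumford theorem \cite{Kem78}, the $\mathrm{SL}(\g)$-orbit of the bracket is closed. Its connected stabiliser $G$ is therefore reductive \cite{Ric77}.

In the proof of Lemma \ref{l:line} we have $H\neq T$, so each element of $\Phi$ is proportional to an element of the root system $\Psi$ of $G$. The set $\Phi$ spans the real character space of $T$. It cannot lie in the union of two proper complementary subspaces, as these would yield commuting non-zero ideals. So $\Psi$ is irreducible. If its rank is at most $8$, then $\dim S\leq\frac32|\Phi|\leq3|\Psi|\leq720$.

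Otherwise $\Psi$ has type $A$, $B$, $C$ or $D$, with standard coordinates $\eta_1,\dots,\eta_N$ and $N\geq9$. The set $\Phi$ is stable under the Weyl group and does not lie on the coordinate axes. So we can scale to make the $\eta_i-\eta_j$ long roots of $\g$, with root vectors $x_{ij}$. By (C1), $x_{12},x_{23},x_{31}$ do not all commute. By symmetry $[x_{ij},x_{jk}]\neq0$ for distinct $i,j,k$, and outside type $A$ the same holds after any changes of sign. There is no root $(\eta_1-\eta_2)/2$, since its root vector would have a non-zero bracket with $x_{23}$, of an impossible weight.

Let $t=[x_{12},x_{21}]$. If $\beta(t)\neq0$, then one of $\beta\pm(\eta_1-\eta_2)$ is a root with the same value on $t$. So $t$ vanishes on roots involving neither $\eta_1$ nor $\eta_2$. As $[t,x_{23}]=[x_{21},[x_{12},x_{23}]]\neq0$, we may scale $t$ to act as $1$ on $x_{23}$. Eigenvalues add under non-zero brackets. So $t$ acts as $1$ on the roots $\pm\eta_i\pm\eta_k$ with $i\leq2<k$, and as $0$ on the roots $\pm\eta_1\pm\eta_2$.

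The remaining roots are multiples of $\eta_1$ and $\eta_2$. If one of them is non-zero on $t$, it must be $\pm\eta_1$ or $\pm\eta_2$. Then $[x_{kj},\g_{\eta_j}]\neq0$ for all $k\neq j$ by symmetry, so $t$ acts as $1$ on all four of $\pm\eta_1,\pm\eta_2$.

Consider the torus spanned by the conjugates of $t$ under permutations of the coordinates. It has a single weight $\alpha_{ij}$ on the roots $\pm\eta_i\pm\eta_j$, possibly a weight $\alpha_{0i}$ on $\pm\eta_i$ for every $i$, and no other non-zero weight. These are the classes in $\mathbb{F}_2^N/\langle(1,\dots,1)\rangle$ of the vectors with two entries, respectively one entry, equal to $1$. So $S$ has matrix type.
\end{proof}

\section{Presenting current algebras}
Here $S$ is any simple Lie algebra and $J=S\otimes\OO_m$. The algebra $\hJ$ is graded by multidegree $d\in\Z^m$ in the $\xi_i$, and by total degree $|d|=\sum d_i$.

\begin{theorem}\label{thm:present}
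The Lie algebra $\hJ$ is presented by its elements of total degree at most $14$, subject to their linear relations and their bracket relations of total degree at most $14$.
\end{theorem}

Let $\hJ_+$ be the part of positive degree. It is generated in degree $1$. Indeed, for $|d|\geq2$, the multidegree $d$ part of $[\hJ_+,\hJ_+]$ is $\hJ_0$-stable and maps onto $J_d$. So it contains $[\hJ_0,\hJ_d]$, and equals $\hJ_d$ because $\hJ$ is perfect.

\begin{lemma}\label{l:vanish}
A $2$-cocycle $\varphi:\bigwedge^2\hJ_+\to\kk$ supported in a multidegree $d$ with $|d|\geq15$ is a coboundary.
\end{lemma}
\begin{proof}
We start with two observations. First, $\varphi(z,y)=0$ if $z$ is central and $y$ has degree at least $2$, because $y\in[\hJ_+,\hJ_+]$. So on pairs of elements of degree at least $2$ we may regard $\varphi$ as defined on $J$.

Second, let $I$ be a set of variables in which $d$ has degree at least $6$. If $\varphi$ vanishes on pairs of elements of $I$-degree at least $2$, then $\varphi=0$. For an element of $I$-degree at least $4$ is, modulo the centre, a sum of brackets of such pairs. As $\hJ_+$ is generated in degree $1$, an element of $I$-degree at least $5$ is exactly such a sum. Now apply the cocycle identity.

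Suppose that some $d_i\geq3$, or that at least four $d_i$ equal $2$. In the first case no pair $(a\xi^A,b\xi^B)$ has multidegree $d$. In the second, any such pair has $|A\cap B|\geq4$. Write $a\xi^A$ as a sum of brackets of two elements, each involving at least two variables from $B$. Their brackets with $b\xi^B$ are central, so $\varphi(a\xi^A,b\xi^B)=0$. In both cases the second observation, applied to all the variables, gives $\varphi=0$.

Otherwise $I=\{i\mid d_i=1\}$ has size $N\geq9$. Absorb the other variables into the perfect algebra $P=S\otimes\kk[\xi_i\mid i\notin I]$. For $A\subseteq I$ with $2\leq|A|\leq N-2$ and $a,b\in P$, put $\varphi_A(a,b)=\varphi(a\xi^A,b\xi^{I\setminus A})$. If $I=A\sqcup B\sqcup D$ with all parts of size at least $2$, then
\begin{equation}\label{eq:cocycle}
\varphi_A(a,[b,c])+\varphi_B(b,[c,a])+\varphi_D(c,[a,b])=0.
\end{equation}
Let $2\leq|A|\leq N-6$, take distinct $i,j\in I\setminus A$, and split the rest of $I$ into $B$ and $D$ of size at least $2$. Sum \eqref{eq:cocycle} over the four ways of adding $i$ to $A$ or $B$, and $j$ to $A$ or $D$. The second and third terms cancel in pairs. As $P$ is perfect,
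\[\varphi_A+\varphi_{A\cup\{i\}}+\varphi_{A\cup\{j\}}+\varphi_{A\cup\{i,j\}}=0.\]
So for $2\leq|A|\leq N-4$ we have $\varphi_A=\psi_A$, where $\psi_A=\psi+\sum_{i\in A}\psi_i$ for certain bilinear forms $\psi$ and $\psi_i$ on $P$.

The $\psi_A$ satisfy \eqref{eq:cocycle} when all parts have size at least $2$, and satisfy $\psi_A(a,b)=\psi_{I\setminus A}(b,a)$ when $|A|=4,5$. In each identity, the effect of moving one index between two parts is independent of the other indices, and every such move occurs within the stated range. So both identities hold for all partitions. The $\psi_A$ therefore define a $2$-cocycle on all of $J$, which becomes a coboundary on $\hJ$. By symmetry $\varphi_A=\psi_A$ for $2\leq|A|\leq N-2$, so the second observation shows that $\varphi$ is the restriction of this coboundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:present}]
Let $E$ be the algebra so presented. The map $E\to\hJ$ is surjective, and bijective in degrees at most $14$, and these degrees generate $E_+$. Suppose its kernel $K$ has lowest degree $r$. Then $E_+/K_{>r}$ is a central extension of $\hJ_+$, which has a graded splitting by Lemma \ref{l:vanish}. The image of the splitting contains the generators, so $K_r=0$, a contradiction.
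\end{proof}

\begin{cor}\label{cor:poly}
For all $m$ we have $h(S,m)\leq(m+1)^{14}h(S,14)$.
\end{cor}
\begin{proof}
The complex $C^\bullet(\hJ,S)$ is the direct sum of its parts supported in the various multidegrees $d$, and each part depends only on the variables occurring in $d$. By Theorem \ref{thm:present}, those with $|d|\geq15$ have no cohomology in degrees $1$ and $2$. There are at most $(m+1)^{14}$ sets of at most $14$ variables.
\end{proof}

\begin{lemma}\label{l:wittbound}
For $S=W(n)$ or $S(n)'$ with $n\geq4$, the number $h(S,14)$ is bounded by a polynomial in $n$.
\end{lemma}
\begin{proof}
Call a space \emph{small} if its dimension is so bounded. Put $W=W(n)$ and $J=S\otimes\OO_{14}$. Let $V=\langle\partial_1,\dots,\partial_n\rangle$, let $\ft\subseteq S$ be the diagonal torus of trace zero, and put $\fb=\ft+V$. This restricted algebra acts on $\hJ$ and $W$, and acts trivially on all the cohomology groups below. In particular, each class is represented by a $\ft$-invariant cocycle. Each $\ft$-weight has multiplicity at most $2n$ in $W$.

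A cocycle of degree $1$ or $2$ is determined by its values with first argument in a generating subspace. By the remark after Lemma \ref{l:witt}, $J$ has a small $\fb$-stable generating subspace. So $H^2(J,\kk)$ is small. Consequently $\hJ$ has small weight spaces and a small $\fb$-stable generating subspace $Q$. Thus $H^1(\hJ,M)$ is small for $M=S$, $W$ and $W/S$. It remains to bound $H^2(\hJ,W)$.

Let $C^\bullet=C^\bullet(\hJ,W)$, and let $\varphi$ be a $\fb$-invariant $2$-cocycle. The span of $\varphi(Q,\hJ)$ is $V$-stable, so it is zero if it lies in $\m W$. Hence $\varphi$ is determined by a $\ft$-invariant map $Q\otimes\hJ\to W/\m W$, and $H^2((C^\bullet)^\fb)$ is small.

Since $W$ is free over $u(V)$, each $C^q$ is injective over $u(\fb)$. So there is a spectral sequence
\[H^p(u(\fb),\kk)\otimes H^q(C^\bullet)\Rightarrow H^{p+q}((C^\bullet)^\fb).\]
The differentials leaving $H^2(C^\bullet)$ have targets with $(p,q)=(2,1)$ and $(3,0)$. These are small, as $H^p(u(\fb),\kk)$ embeds in the $p$th symmetric power of $V^*$. Therefore $H^2(C^\bullet)$ is small.
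\end{proof}

\section{Degenerating in short steps}
\begin{theorem}\label{thm:short}
Suppose $S$ is simple and not terminal. Then $S\rightsquigarrow(S',m)$ for some $S'$ and some $m\leq27$. For any such pair and all $l\geq0$,
\[h(S,l)\leq2^{26m/27}\,h(S',m+l).\]
\end{theorem}

The theorem follows from the next two lemmas, since $m-1\leq26m/27$ when $m\leq27$. Put $\g=S_p$.

\begin{lemma}
Choose $S\rightsquigarrow(S',m)$ with $\dim S'$ as large as possible and, subject to this, with $m$ as large as possible. Then $m\leq27$.
\end{lemma}
\begin{proof}
Suppose $m\geq28$. We raise the degrees of the $\xi_i$ as far as we can, and then show that they can be raised further. Start with an integral filtration $v$, and let $d_1,\dots,d_r\in\Z$ be the degrees of a homogeneous basis of $S'$.

\emph{Step 1: moving the degrees.} Any $u\in\R^m$ grades $\Der J$, with $\xi_i$ in degree $u_i$ and $S'$ in degree $0$. This induces a filtration on $\bar\g\subseteq\Der J$, compatible with its grading, and $J\subseteq\gr_u\bar\g\subseteq\Der J$. Lift a homogeneous basis of $\bar\g$ adapted to this filtration. For small $\eta>0$ we obtain a filtration $v+\eta u$ of $\g$ with graded algebra $\gr_u\bar\g$.

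If $u=(1,\dots,1)$, transitivity shows that $\gr_u\bar\g$ contains all the $\partial_i$. So it is semisimple with minimal ideal $J$. Once the $\partial_i$ are present, the same holds for every $u$. We may therefore assume that the $\xi_i$ have degrees $w_i$ with $1,w_1,\dots,w_m$ linearly independent over $\mathbb{Q}$.

Let $\Omega$ be the set of $s\geq0$ for which some maximal filtration has minimal ideal $S''\otimes\OO_m$, where $S''$ has degrees $d_1,\dots,d_r$ and $\xi_i$ has degree $w_i+s$. Then $0\in\Omega$, and by the construction just given, $\Omega$ has no largest element.

The set $\Omega$ is bounded. For large $s\in\Omega$, the degrees of the minimal ideal are at least $-c=\min d_a$. So the filtration is at least $-2c$ on $S$ by Lemma \ref{l:lift}, and at least $-2^{\dim\g}c$ on $\g$ by Lemma \ref{l:socle}. But by transitivity it takes the value $-w_1-s$.

\emph{Step 2: passing to the limit.} Let $s=\sup\Omega$, so $s\notin\Omega$, and choose $s_j\in\Omega$ tending to $s$. For each $j$ take a corresponding filtration and an adapted basis, whose first members lift the tensor product basis of the minimal ideal, in a fixed order. The degree vectors $\delta^j$ are bounded, since each graded algebra embeds in the derivations of its minimal ideal. Passing to a subsequence, we may assume that they converge to some $\delta^\infty$. We may also assume that neither the set of non-zero structure constants, nor the subset surviving in the graded algebra, depends on $j$.

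Use only the first basis from now on. On it, $\delta^1$ and $\delta^\infty$ define filtrations $v_1$ and $v_\infty$. Let $\bar\g$ and $J=S'\otimes\OO_m$ now refer to $v_1$, and put $\bar\g_\infty=\gr_{v_\infty}\g$. Then $\delta^1$ also defines a filtration of $\bar\g_\infty$, compatible with its grading, whose graded algebra is $\bar\g$. So $\bar\g_\infty$ is semisimple, and its minimal ideal $J_\infty\cong S_\infty\otimes\OO_{m_\infty}$ satisfies $J\subseteq\gr J_\infty$.

\emph{Step 3: $J_\infty$ is not simple.} By Lemma \ref{l:lift}, $\hJ_\infty$ has a filtration whose graded algebra is a quotient of $\hJ$, compatibly with both degrees. An element of $\hJ$ of degree $d\in\Z$ for the grading of $S'$ and of multidegree $\alpha$ has $v_\infty$-degree $d+\sum\alpha_i(w_i+s)$. Its $v_1$-degree is smaller by $(s-s_1)|\alpha|$. So within one $v_\infty$-degree, larger $v_1$-degree means smaller total degree.

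Choose a homogeneous basis of $\hJ$ in total degrees at most $14$, and lift the images of its members to homogeneous generators of $\hJ_\infty$. They satisfy the relations of Theorem \ref{thm:present} up to error terms. Each error term is a multiple of a generator with the same $v_\infty$-degree as the relation and smaller total degree.

Let $\chi\in\Z^m$ be the multidegree of a relation minus that of one of its error terms. Then $\sum\chi_i(w_i+s)\in\Z$ and $|\chi|>0$, and $\chi$ has at most $14+13=27$ non-zero entries. If $\chi'$ is another such vector, then $|\chi'|\chi-|\chi|\chi'$ has integral product with $w$, so it is zero. Thus all these vectors are proportional. As $m\geq28$, there is an $i$ with $\chi_i=0$ for all of them.

The Lie algebra $E$ defined by the perturbed relations is therefore graded by degree in $\xi_i$. It is finite-dimensional, since its graded algebra for total degree is a quotient of $\hJ$. So its part of positive degree in $\xi_i$ is a nilpotent ideal. The image of this ideal under $E\twoheadrightarrow J_\infty$ contains lifts of $S'\otimes\xi_i$, so it is non-zero. Hence $m_\infty>0$, and $v_\infty$ is not split.

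\emph{Step 4: conclusion.} Let $R$ be the radical of $J_\infty$. Then $\gr R\cap J\subseteq S'\otimes\m$, so $\dim S_\infty\geq\dim S'$. Also $\dim J_\infty\geq\dim J$. Our choice of $(S',m)$ forces $\dim S_\infty=\dim S'$ and then $m_\infty=m$. Comparing dimensions gives
\[\gr J_\infty=J,\qquad\gr R=S'\otimes\m,\qquad\gr[R,R]=S'\otimes\m^2.\]
So $S_\infty$ has degrees $d_a$, and $R/[R,R]\cong S_\infty\otimes\m/\m^2$ has degrees $d_a+w_i+s$. Cancelling in the integral group ring of $\R$ shows that the variables of $J_\infty$ have degrees $w_i+s$. Thus $s\in\Omega$, a contradiction.
\end{proof}

\begin{lemma}
If $S\rightsquigarrow(S',m)$, then $h(S,l)\leq2^{\max(m-1,0)}h(S',m+l)$ for all $l$.
\end{lemma}
\begin{proof}
Let $J=S'\otimes\OO_m\subseteq\bar\g$, and put $\fj=S\otimes\OO_l$ and $K=J\otimes\OO_l$. Apply Lemma \ref{l:lift} to $\g\otimes\OO_l$, with $\OO_l$ in degree $0$. It gives a filtration of $\widehat\fj$ whose graded algebra $K'$ is a perfect central extension of $K$. Fix $i\in\{1,2\}$.

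The complex $C^\bullet(\widehat\fj,S)$ is filtered, with graded complex $C^\bullet(K',\gr S)$. If $Z^i$ and $B^i$ are its cocycles and coboundaries, then $Q=\gr Z^i/\gr B^i$ is a subquotient of $H^i(K',\gr S)$, of dimension $\dim H^i(\widehat\fj,S)$. The action of $\g$ on the complex is restricted, and $S$ acts trivially on its cohomology, so $\g$ does too. Hence $\bar\g$ acts trivially on $Q$.

Since $\gr S\subseteq\Der J$, Lemma \ref{l:inflation} embeds $H^i(K',\gr S)$ in $H^i(\widehat K,\gr S)$. The latter is a quotient of $F=H^i(\widehat K,J)$, because $\gr S/J$ is a trivial module. Thus $Q$ is a trivial subquotient of the $\bar\g$-module $F$. The $\widehat K$-module $J$ has $2^m$ composition factors, all isomorphic to $S'$, so
\[\dim F\leq2^m\dim H^i(\widehat K,S').\]

Suppose $m\geq1$. By transitivity, some $D\in\bar\g$ takes $\xi_1$ to a unit of $\OO_m$. Multiplication on the coefficients makes $F$ an $\OO_m$-module, on which $[D,\xi_1]$ is invertible. So $\dim F\leq2\rank D$. On the other hand, $\rank D\leq\dim F-\dim Q$, since $D$ kills the subquotient $Q$. Hence $\dim Q\leq\frac12\dim F$.
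\end{proof}

\section{Recognising classical algebras}\label{sec:matrix}
\begin{theorem}\label{thm:matrix}
Let $L$ be a simple Lie algebra.
\begin{enumerate}
\item If $L\rightsquigarrow(S',m)$ and $S'$ has matrix type, then $L$ has matrix type.
\item If $L$ has matrix type, then $L$ is classical.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of \textup{(i)}]
Let $v$ be an integral filtration of $\g=L_p$ giving the degeneration. As $\bar\g$ is restricted, it contains $S'_p\otimes1$ and hence the given torus. This acts trivially on $\bar\g/J$, so its non-zero weights on $\bar\g$ are those on $S'$.

Let $\Lambda$ be the $\kk[[\tau]]$-span of the elements $\tau^{-v(x)}x$ in $\g\otimes\kk((\tau))$. It is a restricted Lie lattice with $\Lambda/\tau\Lambda\cong\bar\g$. The iterated $[2]$-powers of any lift of a toral element converge to a toral lift. The centraliser of this lift maps onto the centraliser of the original element. So we can lift a toral basis, one element at a time, to commuting toral elements with the same weight multiplicities. The existence of such a tuple is a constructible condition, so by the Nullstellensatz there is one in $\g$. Its non-zero weight spaces lie in $L$.
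\end{proof}

Part (ii) is a coordinatisation argument of the kind used for root-graded Lie algebras by Berman and Moody \cite{BM92}. For the rest of the section:
\begin{center}\framebox{$L=L_0\oplus\bigoplus L_{ij}$ has matrix type, where $L_{ij}=L_{ji}$ has weight $\alpha_{ij}$.}\end{center}
For fixed $j$, the space $M_j=\bigoplus_iL_{ij}$ is the odd part of a $\Z/2$-grading. By simplicity $L=M_j+[M_j,M_j]$, so
\begin{equation}\label{eq:full}
L_{ik}=[L_{ij},L_{jk}]\qquad\text{for distinct }i,j,k.
\end{equation}

\begin{lemma}\label{l:faithful}
If $i,j,k$ are distinct and $x\in L_{ij}$ commutes with $L_{jk}$, then $x=0$.
\end{lemma}
\begin{proof}
Fix $j$. By \eqref{eq:full}, the space $N_i$ of such $x$ is independent of $k$. It follows that $N=\bigoplus_iN_i$ is a module for the even part of the grading. So is $[N,M_j]$, which lies in $L_0$ and therefore commutes with $L_{ik}$ for $i,k\neq j$. For $k\neq i$, the Jacobi identity shows that $[N_i,L_{ij}]$ maps $L_{kj}$ into $N$. By \eqref{eq:full} it also maps $L_{ij}$ into $N$. So $N+[N,M_j]$ is a proper ideal, and $N=0$.
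\end{proof}

Let $i,j$ be indices, possibly equal, and let $\Sigma$ be a set of other indices. A family of linear maps $f_k:L_{ik}\to L_{jk}$, for $k\in\Sigma$, is \emph{compatible} if it commutes with $\ad L_{kl}$ for all distinct $k,l\in\Sigma$.

\begin{lemma}\label{l:extend}
If $|\Sigma|\geq3$, a compatible family extends uniquely to a compatible family on all indices other than $i,j$.
\end{lemma}
\begin{proof}
Let $q$ be a new index and $c\in L_{iq}$. We need $[f_q(c),d]=f_l([c,d])$ for $l\in\Sigma$ and $d\in L_{ql}$. By Lemma \ref{l:faithful}, this condition for a single $l$ has at most one solution. Given $k\in\Sigma$, write $c=\sum[c',d']$ with $c'\in L_{ik}$ and $d'\in L_{kq}$. By the Jacobi identity, $\sum[f_k(c'),d']$ is a solution for every $l\neq k$. As $|\Sigma|\geq3$, the solutions for different $k$ agree. Their common value defines $f_q(c)$, and gives compatibility in both directions.
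\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}\textup{(ii)}]
Let $A_{ji}$ be the space of compatible families defined on all indices other than $i,j$. Compose families where both are defined, and extend by Lemma \ref{l:extend}. As there are at least $7$ indices, this makes $A=\bigoplus A_{ji}$ a finite-dimensional associative algebra, with orthogonal idempotents $1_i\in A_{ii}$. Each non-zero $a\in L_{ij}$ acts by $\ad a$ to give non-zero elements $a_{ij}$ and $a_{ji}$. For distinct $i,j,k$ and $b\in L_{jk}$ we have $a_{ij}b_{jk}=[a,b]_{ik}$.

Let $B\subseteq A\times A^{\mathrm{op}}$ be generated by the $e_i=(1_i,1_i)$ and the $\hat a_{ij}=(a_{ij},a_{ji})$. The same relations hold in $B$. The exchange involution preserves $B$, fixes $e_i$, and swaps $\hat a_{ij}$ with $\hat a_{ji}$. For $i\neq j$ the space $e_iBe_j$ consists of the $\hat a_{ij}$. Indeed, a product can be shortened wherever three consecutive indices are distinct, and a product $\hat a_{ij}\hat b_{ji}\hat c_{ij}$ can be shortened after expanding $c$ by \eqref{eq:full}.

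By \eqref{eq:full}, the $\hat a_{ij}$ generate a non-zero idempotent ideal. So they do not all vanish in some quotient $\bar B$ which is simple as an algebra with involution. Such an algebra is $\End V\times(\End V)^{\mathrm{op}}$ or $\End V$, and its self-adjoint elements form a Lie algebra $\mathfrak{h}=\mathfrak{gl}(V)$ or $\mathfrak{o}(V,b)$. By \eqref{eq:full} each $e_i$ survives in $\bar B$, so $\dim V\geq7$.

Let $\tilde a$ be the image of $\hat a_{ij}+\hat a_{ji}$. These elements span the off-diagonal part of $\mathfrak{h}$, so they generate a non-zero ideal $\mathfrak{k}$. Let $\mathfrak{l}\subseteq L\times\mathfrak{k}$ be generated by the spaces $\Gamma_{ij}=\{(a,\tilde a)\mid a\in L_{ij}\}$. For distinct indices we have $[\Gamma_{ij},\Gamma_{jk}]=\Gamma_{ik}$ and $[\Gamma_{ij},\Gamma_{kl}]=0$. Hence $\mathfrak{l}_0=\sum[\Gamma_{ij},\Gamma_{ij}]$ normalises every $\Gamma_{kl}$, and $\mathfrak{l}=\mathfrak{l}_0+\sum\Gamma_{ij}$.

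The kernel of $\mathfrak{l}\to L$ lies in $\mathfrak{l}_0$, so it is central. Thus $\mathfrak{k}$ is a non-zero quotient of a perfect central extension of $L$, and $L$ is a composition factor of $\mathfrak{h}$.
\end{proof}

\section{Main theorem for arbitrary simple Lie algebras}
\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following properties. Let $L$ be a simple Lie algebra of dimension $n$ over an algebraically closed field of characteristic $2$.
\begin{enumerate}
\item Either $L$ is classical, or $\dim H^1(L,L)+\dim H^2(L,L)\leq Cn^{0.97}$.
\item We have $\dim\Aut(L)\geq n-Cn^{0.97}$. In particular, $\Aut(L)$ is infinite if $n$ is sufficiently large.
\item If $n>248$ and $L$ is not classical, then $L$ has a proper $\Aut(L)$-stable subalgebra of codimension at most $Cn^{0.97}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Starting from $L$, apply Theorem \ref{thm:short} repeatedly until a terminal algebra $S$ is reached. Let $m$ be the total number of variables introduced, so that $2^m\dim S\leq n$. Suppose $L$ is not classical. Then $S$ does not have matrix type, by Theorem \ref{thm:matrix}. Lemma \ref{l:inflation}, Theorem \ref{thm:short} and Corollary \ref{cor:poly} give
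\[\dim H^1(L,L)+\dim H^2(L,L)\leq h(L,0)\leq2^{26m/27}(m+1)^{14}\,h(S,14).\]
If $\dim S\leq720$, then $h(S,14)$ is bounded by an absolute constant. Otherwise Theorem \ref{thm:terminal} shows that $S$ is $W(r)$ or $S(r)'$ with $2^r\leq\dim S$. Then $h(S,14)$ is bounded by a polynomial in $\log n$, by Lemma \ref{l:wittbound}. Since $26/27<0.97$, part (i) follows.

The $\GL(L)$-orbit of the bracket has dimension $n^2-\dim\Aut(L)$, and its tangent space consists of $2$-cocycles. The $2$-coboundaries form a space of dimension $n^2-\dim\Der L$. Hence
\begin{equation}\label{eq:orbit}
\dim\Der L-\dim\Aut(L)\leq\dim H^2(L,L).
\end{equation}
This gives (ii) when $L$ is not classical. If $L$ comes from $\mathfrak{gl}(V)$, then $\mathrm{PGL}(V)$ acts faithfully on it. If it comes from $\mathfrak{o}(V,b)$, then $V$ has a non-degenerate alternating subspace $V'$ of codimension at most $2$. The group $\mathrm{Sp}(V')$ acts on $L$ with finite kernel, and by Section \ref{sec:classical} it has dimension at least $n-2\sqrt n$. So (ii) holds in all cases.

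For (iii), let $G=\Aut(L)^\circ$. By \eqref{eq:orbit}, the stable subalgebra $\{x\in L\mid\ad x\in\Lie(G)\}$ has the required codimension. Suppose it is all of $L$. Then $L$ is a faithful irreducible $G$-module, so $G$ is reductive, and $L$ is an ideal of $\Lie(G)$. But the non-abelian composition factors of the Lie algebra of a reductive group are classical or have dimension at most $248$ \cite{Hog82}.
\end{proof}

\begin{remark}\label{rem:finite}
The theorem fails for semisimple algebras. Let $\s=\langle e,h,f\rangle$, with $[h,e]=e$, $[h,f]=f$ and $[e,f]=h$. Its nilpotent elements form the plane $\langle e,f\rangle$, and $Q=\s_p/\s$ is abelian with basis $e^{[2]},f^{[2]}$; see \cite[\S4]{ST24}. An automorphism of $\s$ is determined by its action on this plane, and it is a scalar on $Q$ only if it is trivial.

For $r\geq5$, choose $A_4,\dots,A_r$ generating $\End Q$. Let $L\subseteq\s_p^{\oplus r}$ be the preimage of
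\[\{(u,\ u',\ u+u',\ u+A_4u',\ \dots,\ u+A_ru')\mid u,u'\in Q\}.\]
Then $L$ is semisimple of dimension $3r+4$. An automorphism fixing each of its $r$ minimal ideals is given by a tuple $(g_1,\dots,g_r)\in\Aut(\s)^r$ preserving this subspace. The $g_i$ must then agree on $Q$ and commute with the $A_j$, so they are trivial. Hence $\Aut(L)$ is finite.
\end{remark}

\end{document}
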